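\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\Num}{\mathsf{N}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ch}{Ch}
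\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Effective bounds of Shafarevich type]{Effective bounds of Shafarevich type with optimal growth in the volume and in the base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C05, 14D06, 14J10}

\begin{abstract}
Over a curve of Euler characteristic $-\chi<0$, the nonisotrivial smooth families of canonically polarized $n$-folds of volume at most $v$ form at most $(2v)^{Cv\chi}$ deformation types, where $C$ is effectively computable from $n$. Examples show that the logarithm of this bound has the optimal order of growth in each of $v$ and $\chi$ separately. The method applies to bases of every dimension and makes the boundedness theorem of Kov\'acs and Lieblich effective.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

\subsection{Families of curves}
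Let $B$ be a smooth complex projective curve of genus $q$, let $S\subset B$ consist of $s$ points, and assume that
$$\chi:=2q-2+s>0.$$
Parshin \cite{P} and Arakelov \cite{A} proved Shafarevich's conjecture that $B\setminus S$ carries only finitely many nonisotrivial smooth families of curves of a given genus $g\geq2$. Caporaso \cite{C} showed that their number is bounded in terms of $(g,q,s)$, and Heier \cite{H04} found an explicit bound. See \cite{KLW} for recent work motivated by the problem of improving it.

\subsection{Fibers of arbitrary dimension}
Families of higher dimensional manifolds need not be rigid, so one counts them up to deformation. As in \cite{HT} and \cite{KL}, only the part of a family over the open base is taken into account.

\begin{definition}
Let $U$ be a smooth connected quasi-projective variety. An {\it admissible family} over $U$ is a smooth projective morphism $f:X^\circ\to U$ whose fibers are connected, have ample canonical bundle, and are not all isomorphic. A {\it deformation} is a smooth projective morphism $\XX\to U\times T$, with $T$ a connected quasi-projective variety, which is admissible over every $U\times\{t\}$. Occurring in a common deformation generates an equivalence relation, whose classes are the {\it deformation types}.

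We write $\Num(U;n,v)$ for the number of deformation types whose fibers $F$ have dimension $n$ and volume $K_F^n\leq v$.
\end{definition}

Following work of Bedulev and Viehweg \cite{BV}, Kov\'acs and Lieblich \cite{KL} bounded the number of deformation types with a given Hilbert polynomial. Their bound holds over bases of any dimension and is uniform, but not effective. For other classes of polarized varieties, see \cite{Sh}.

Over curves, Heier \cite[Theorem 1.3]{H09} gave an effective bound which involves two moving intersection numbers on the total space. Heier and Takayama \cite[Theorem 1.1]{HT} replaced it by a bound in terms of $(q,s,n,v)$, which is the best one known to us. It is doubly exponential in $v$, and for fixed $v$ its logarithm grows at least like $\chi^{n+3}$. We prove the following.

\begin{theorem}\label{curve}
There is a constant $C$, effectively computable from $n$, such that for all $(B,S)$ as above and all $v\geq1$,
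$$\Num(B\setminus S;n,v)\leq(2v)^{Cv\chi}.$$
\end{theorem}

\begin{theorem}\label{lower}
For every $n\geq1$ there are $c>0$ and $v_0$ with the following property. For every $q\geq2$ there is a curve $B$ of genus $q$ such that, for all finite $S\subset B$ and all $v\geq v_0$,
$$\Num(B\setminus S;n,v)\geq v^{c(v+\chi)}.$$
\end{theorem}

For $q\geq2$, the largest value of $\log\Num$ among bases of type $(q,s)$ therefore has exact order $v\log v$ when $(q,s)$ is fixed, and exact order $\chi$ when $v\geq v_0$ is fixed.

\subsection{Bases of arbitrary dimension}
Let $Y$ be a connected projective manifold of dimension $r\geq1$, let $D\subset Y$ be a reduced divisor, possibly empty, and put $U=Y\setminus D$. By resolution of singularities, every base has this form. Let $H$ be a very ample divisor with
\begin{equation}\label{hyp}
(K_Y+D)\cdot H^{r-1}\leq H^r=:\delta.
\end{equation}
Any large multiple of an ample divisor will do.

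\begin{theorem}\label{general}
There is a constant $C$, effectively computable from $n$ and $r$, such that for all $v\geq1$,
$$\Num(U;n,v)\leq
\begin{cases}
(2v)^{Cv\delta}&\text{if $r=1$ or $D=\emptyset$},\\
(2v\delta)^{Cv\delta}&\text{in all cases}.
\end{cases}$$
\end{theorem}

Theorem \ref{curve} is the case $r=1$, with $\deg H=2q+1+s\leq4\chi$. Pulling the examples of Theorem \ref{lower} back to $B\times\PP^{r-1}$ shows that, for every $r$, the first bound has optimal logarithmic order in $v$ and in $\delta$ separately.

\begin{remark}
Two questions remain open here. We do not determine the order of $\log\Num$ when $v$ and $\chi$ tend to infinity together. We also do not know whether the first bound in Theorem \ref{general} holds for noncompact bases of dimension at least two.
\end{remark}

As in \cite{H09}, we encode a family by a single projective model. We do not, however, count the components of a whole Chow variety. Instead, we show that the Chow forms which actually occur lie in an algebraic set whose dimension is linear in $v\delta$ and whose degree is controlled.

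To do so, we regard the model as a branched cover of a fixed manifold $Z$. Its restriction to a curve $\Gamma\subset Z$ is controlled by a Hurwitz space and the semipositivity of Hodge bundles. The cover is then recovered order by order along $\Gamma$, by linear equations with small kernels. The principle behind this step, that extensions of a curve are governed by negative twists of its normal bundle, is classical; see \cite{Lv} and \cite{CD}. Finally we impose smoothness over $U$. This needs a separate argument, because singular fibers can move off $D$ under deformation.

\section{Proof of Theorem \ref{general}}

\subsection{Conventions and a B\'ezout estimate}
All constants implied by $O(\cdot)$ are effectively computable from $n$ and $r$. By \cite[Corollary 4.2]{H02} there is an explicit $m=m(n)\geq2$ such that $mK_F$ is very ample for every canonically polarized $n$-fold $F$.

Fix a \emph{finite} collection of admissible families over $U$ with a common value of
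$$d:=m^nK_F^n\geq2.$$
We shall divide it into $d^{O(d\delta)}$ parts, respectively $(d\delta)^{O(d\delta)}$ parts, such that the members of each part occur in one deformation over an irreducible base. The constants will not depend on the collection. Since $d\leq m^nv$ takes at most $v$ values, this proves Theorem \ref{general}. In the course of the proof we may {\it split} the collection into $d^{O(d\delta)}$ subcollections a bounded number of times.

The degree of a closed algebraic set is the sum of the degrees of all its irreducible components. It does not increase on passing to the closure of a linear projection. By B\'ezout's inequality \cite[Proposition 2.3]{HS}, the subset of an affine algebraic set $J$ cut out by any number of polynomials of degree at most $\epsilon$, where $\epsilon\geq1$, has degree at most
\begin{equation}\label{bezout}
\epsilon^{\dim J}\deg J.
\end{equation}
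We call a subset of an affine space {\it small} if it lies in a closed algebraic set of dimension $O(d\delta)$ and degree $d^{O(d\delta)}$. The inequality $\binom{a+b}{b}\leq(3(a+b)/b)^b$ and monotonicity give
\begin{equation}\label{binom}
\binom{a+b}{b}\leq d^{O(t)}\qquad\text{if } t\geq1,\quad a\leq d^{O(1)}t,\quad b=O(t).
\end{equation}

\begin{lemma}\label{linear}
Let $\Sigma$ be a finite set of points $(p,z)\in\CC^a\times\CC^M$ whose projection to $\CC^a$ is small. Divide $z$ into blocks $z_1,\dots,z_w$, and give weight $j$ to the coordinates in $z_j$. Suppose that the points of $\Sigma$ satisfy polynomial systems
$$\Lambda_j(p)\,z_j=Q_j(p,z_1,\dots,z_{j-1})\qquad(1\leq j\leq w)$$
of degree at most $\epsilon$ in $p$, where $\Lambda_j$ is a matrix and $Q_j$ has weighted degree at most $j$ in $z$. Suppose also that $\dim\ker\Lambda_j(p)\leq c_j$ on $\Sigma$. If
$$\epsilon,w\leq d^{O(1)},\qquad M\leq d^{O(1)}\delta,\qquad\textstyle\sum_jc_j=O(d\delta),$$
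then $\Sigma$ is small.
\end{lemma}

\begin{proof}
Let $M_j$ be the size of the $j$-th block. We may assume $c_j\leq M_j$ and $\epsilon\geq1$. Replace the $j$-th system by $M_j-c_j$ general linear combinations of its equations, together with $c_j$ equations $\lambda(z_j)=t$. Here the $\lambda$ are general linear forms and the $t$ are new variables. Adjoin the new variables to $p$; the set of values of $p$ remains small. The matrices $\Lambda_j$ are now square, and they are invertible on the finite set $\Sigma$.

Let $J$ be an algebraic set of dimension $O(d\delta)$ and degree $d^{O(d\delta)}$ containing the values of $p$. Let $J_1$ be a component of $J$, of dimension $e$. Over the open subset of $J_1$ where all $\Lambda_j$ are invertible, the solutions form the graph of a morphism. These graphs cover $\Sigma$.

The degree $\Delta$ of the closure of such a graph is the number of its points on $e$ general affine hyperplanes. Replace each coordinate of weight $j$ by $\zeta^j+\alpha$, with a new variable $\zeta$ and a general constant $\alpha$. We obtain a system on $J_1\times\CC^M$ with at least $\Delta\prod_jj^{M_j}$ isolated solutions.

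Consider the very ample bundle $\OO(\epsilon,1)$ on $\overline{J_1}\times\PP^M$. The equations of the $j$-th system are sections of its $j$-th power, and the $e$ hyperplanes give sections of its $w$-th power. B\'ezout's inequality, after cancelling $\prod_jj^{M_j}$, yields
$$\Delta\leq(w\epsilon)^e\binom{M+e}{e}\deg J_1.$$
Now sum over $J_1$ and use \eqref{binom}.
\end{proof}

\subsection{Numerical estimates}
On a projective manifold $V$ of dimension $k$ with a very ample divisor $A$, we write $\deg\cL=\cL\cdot A^{k-1}$.

\begin{lemma}\label{sections}
Suppose that $\deg\cL\leq tA^k$ for an integer $t\geq0$. Then no nonzero section of $\cL$ vanishes to order greater than $t$ at all points of a transversal intersection of $k$ members of $|A|$. In particular, $h^0(\cL)\leq\binom{t+k}{k}A^k$.
\end{lemma}

\begin{proof}
The smooth complete intersection curves through these $A^k$ points sweep out a dense subset of $V$. On each of them, such a section has more than $\deg\cL$ zeros and hence vanishes.
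\end{proof}

For each family, choose a smooth projective compactification $f:X\to Y$.

\begin{lemma}\label{arakelov}
For positive integers $\nu,l=O(1)$, we have
$$h^0(X,\nu K_X+lf^*H)=O(d\delta).$$
\end{lemma}

\begin{proof}
We use the Arakelov inequality of Viehweg and Zuo in the form \cite[Proposition 2.1]{MVZ}. Let $f':X'\to Y'$ be a semistable family of $n$-folds over a curve, smooth outside $S'$, with $\#S'\geq2$ if $Y'=\PP^1$. Then every invertible subsheaf of $f'_*\omega_{X'/Y'}^\nu$ has degree at most $\frac{n\nu}2\deg(K_{Y'}+S')$.

Let $Y_1\subset Y$ be a general complete intersection curve for $|H|$, and let $X_1=f^{-1}(Y_1)$, a connected manifold. Let $S_1$ consist of $Y_1\cap D$ and three more points. By \eqref{hyp}, $\deg(K_{Y_1}+S_1)\leq r\delta+3$. Choose a cyclic cover $\tau:Y'\to Y_1$ of sufficiently divisible degree which is totally ramified over $Y_1\cap D$ and \'etale outside $S_1$. The pullback of $X_1$ has a semistable model $X'$ by \cite{KKMS}.

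Pluricanonical forms pull back. Hence an invertible subsheaf $\cL\subset f_*\omega_{X_1}^\nu$ gives an inclusion $\tau^*\cL\subset f'_*\omega_{X'/Y'}^\nu\otimes\omega_{Y'}^\nu$. Applying the inequality with $S'=\tau^{-1}(S_1)$ and dividing by $\deg\tau$, we obtain
$$\deg\cL\leq(\tfrac n2+1)\,\nu\,(r\delta+3).$$

Now fix a general intersection of $r$ members of $|H|$. Suppose that a section of $f_*\OO_X(\nu K_X+lf^*H)$ vanishes to order greater than $t$ at these $\delta$ points. If it is nonzero over a general $Y_1$ through them, it gives an $\cL$ as above with $\deg\cL\geq(t+1-l)\delta$. For a suitable $t=O(1)$, the section must therefore be zero. The direct image has rank $h^0(F,\nu K_F)$, which is $O(d)$ by Lemma \ref{sections} applied to $(F,mK_F)$. So the vanishing imposes $O(d\delta)$ linear conditions.
\end{proof}

Put $N=2(n+r)+1$ and
$$Z=Y\times(\check\PP^N)^n,\qquad A=H+h_1+\dots+h_n,\qquad k=\dim Z,$$
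where $h_i$ is the hyperplane class of the $i$-th dual projective space. Then $\delta\leq A^k=O(\delta)$ and $\deg K_Z\leq O(\delta)$.

The next lemma allows us to take the coefficients of our forms in fixed line bundles. Its proof uses the polynomial method for sets with few distances \cite{LRS}, which is applied to lattices in \cite{RS}.

\begin{lemma}\label{bundles}
Let $V$ be $Y$ or $Z$, with its given polarization. There is a list of $d^{O(\delta)}$ line bundles on $V$ with the following property. If $\deg\cL=O(d\delta)$ and $|\cL|$ is nonempty without fixed components, then for some $\cL^+$ in the list, $\cL^+\otimes\cL^{-1}$ is globally generated of degree $O(\delta)$.
\end{lemma}

\begin{proof}
Write $A$ for the polarization in both cases. For each numerical class which occurs, choose a representative $\cL_0$ and put
$$\cL^+=\cL_0(K_V+(\dim V+1)A).$$
Kodaira vanishing and Castelnuovo--Mumford regularity give the global generation. It remains to count the numerical classes. We may fix their degree $e=O(d\delta)$ and assume $\dim V\geq2$.

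Let $V_2\subset V$ be a smooth complete intersection surface. By the Lefschetz theorem, numerical classes on $V$ inject into those on $V_2$. On $V_2$, both $A^2$ and $|K_{V_2}\cdot A|$ are $O(\delta)$, and so is $b_1$, by restriction to a curve. The bundle $\Omega^1_{V_2}(2A)$ is globally generated, so it satisfies $c_2\leq c_1^2$, and its $c_1^2$ is $O(\delta)$ by the Hodge index theorem. It follows that $b_2(V_2)=O(\delta)$. Thus the Picard number $\rho$ of $V_2$ is $O(\delta)$.

Our classes have nonnegative square on $V_2$. For two distinct ones $\alpha,\alpha'$ of degree $e$, the Hodge index theorem gives
$$1\leq-(\alpha-\alpha')^2\leq(\alpha+\alpha')^2\leq t:=\lfloor4e^2/\delta\rfloor=O(d^2\delta).$$
The function $z\mapsto\prod_{j=1}^t(j+(z-\alpha)^2)$ vanishes at all of these classes except $\alpha$, where it is nonzero. These functions are therefore linearly independent. They are polynomials of degree at most $t$ in $z^2$ and the $\rho$ coordinates of $z$. So there are at most $\binom{t+\rho+1}{\rho+1}\leq d^{O(\delta)}$ of them, by \eqref{binom}.
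\end{proof}

\subsection{Two forms attached to a family}
By Popa and Schnell \cite[Theorem 1.4]{PS}, the sheaf $f_*\omega_X^m\otimes\OO_Y(m(r+1)H)$ is globally generated. Consequently the linear system of
$$L=mK_X+(m(r+1)+1)f^*H$$
embeds $X^\circ$. General sections $x_0,\dots,x_N$ of $L$ define an injective immersion of $X^\circ$. In particular, they embed every fiber over $U$ in $\PP^N$ with $\OO(1)=\OO(mK_F)$. After blowing up outside $X^\circ$, we obtain a morphism $x:X\to\PP^N$. Its hyperplane class $M$ is such that $L-M$ is effective, and we regard the $x_i$ as sections of $M$.

The incidence variety
$$I=\{(p,u^1,\dots,u^n)\in X\times(\check\PP^N)^n\mid u^i\cdot x(p)=0\text{ for all }i\}$$
is a $(\PP^{N-1})^n$-bundle over $X$, with $K_I=K_X+nM-N\sum h_i$. The natural map $\pi:I\to Z$ is generically finite of degree $d$.

Choose one curve $\Gamma\subset Z$, cut out by $k-1$ members of $|A|$, which is general for all families in the collection. Its genus $\gamma$ is $O(\delta)$. By Bertini's theorem, $C=\pi^{-1}(\Gamma)$ is a smooth connected curve, and $\pi$ is finite over a neighborhood of $\Gamma$.

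\begin{lemma}\label{model}
The genus $g$ of $C$ and the degree of $M|_C$ are $O(d\delta)$. There is a divisor $L'$ on $I$ with $\deg L'|_C=O(d\delta)$ which has four nonzero sections $w_0,\dots,w_3$ that embed $C$ in $\PP^3$.
\end{lemma}

\begin{proof}
Take $L'=K_I+(k+2)\pi^*A+M$. By the Koszul complex of $C$ and Kawamata--Viehweg vanishing, $H^0(I,L')$ maps onto the space of sections of the very ample divisor $L'|_C=K_C+3\pi^*A+M$. This gives the $w_j$. By Riemann--Roch on $C$, all the estimates follow once we show that $h^0(I,L')=O(d\delta)$.

Substitute $u^i=S_ix$, where the $S_i$ are variable skew-symmetric matrices, and put $t=k+2-N$. A section of $L'$ becomes a polynomial of degree $t$ in each $S_i$, with coefficients in
$$H^0\big(X,K_X+(n+1+nt)M+(k+2)f^*H\big).$$
The substitution is injective, because $S_ix$ runs through all linear forms vanishing at $x$. Since $L-M$ is effective, Lemma \ref{arakelov} completes the proof.
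\end{proof}

Let $y=(x_iw_j)_{i,j}$. These are sections of $\cM=\OO_I(M+L')$ which embed $C$ in $\PP^{N'}$, where $N'=4N+3$. Over a neighborhood of $\Gamma$, the map $\pi$ is finite and flat and $y$ has no base points. The complement of this neighborhood has codimension at least two, since every divisor meets $\Gamma$. Norms under $\pi$ therefore extend to $Z$. With new variables $u=(u_{ij})$, we obtain
$$\Phi'=\Nm(u\cdot y)\in H^0(Z,\cN_f)\otimes\CC[u]_d,$$
where $\cN_f$ is a line bundle of degree $\deg\cM|_C=O(d\delta)$. The coefficients of $\Phi'$ have no common zero on $\Gamma$. In particular $\Phi'$ is {\it primitive}, meaning that its coefficients do not all vanish on a divisor.

Let $\mathsf P$ be the space of polynomials of multidegree $(d,\dots,d)$ in $n+1$ covectors $u^0,\dots,u^n$ on $\CC^{N+1}$. The Chow forms of the fibers define a morphism from $U$ to the projective space of lines in $\mathsf P$. It is given by a primitive section
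$$\Ch\in H^0(Y,\cA_f)\otimes\mathsf P$$
without zeros on $U$, for some line bundle $\cA_f$.

The Chow form of each fiber is irreducible. Hence $\Ch$ remains primitive when viewed as a form in $u^0$ with coefficients in the bundle $\cA_f(d\sum h_i)$ on $Z$. At a general point of $Z$ it has the same $d$ linear factors as the primitive form $\Nm(u^0\cdot x)$. The two forms thus agree up to an isomorphism of line bundles, and $\cA_f\cdot H^{r-1}\leq\deg M|_C=O(d\delta)$.

By Lemma \ref{bundles}, after splitting the collection there are line bundles $\cN$ on $Z$ and $\cA$ on $Y$, independent of the family, such that
$$\cJ=\cN\otimes\cN_f^{-1}\qquad\text{and}\qquad\cJ'=\cA\otimes\cA_f^{-1}$$
are globally generated of degree $O(\delta)$. Choose a section $\phi$ of $\cJ$ which is not identically zero on $\Gamma$, and sections $\phi_0,\dots,\phi_r$ of $\cJ'$ with no common zero. Put
\begin{align*}
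\Phi&=\phi\,\Phi'\in H^0(Z,\cN)\otimes\CC[u]_d,\\
\bc&=(\phi_0\Ch,\dots,\phi_r\Ch)\in H^0(Y,\cA)\otimes\mathsf P^{r+1}.
\end{align*}
These two vector spaces do not depend on the family. By Lemma \ref{sections}, their dimensions are at most $d^{O(1)}\delta$.

\subsection{The restriction to the curve $\Gamma$}

\begin{proposition}\label{restriction}
The forms $\Phi|_\Gamma$ make up a small subset of $H^0(\Gamma,\cN)\otimes\CC[u]_d$.
\end{proposition}

\begin{proof}
We may fix the genus $g$ of $C$. This fixes the degree $b=O(d\delta)$ of the branch divisor of $C\to\Gamma$. Choose a positive power $\cL$ of $\OO_\Gamma(A)$, of degree $O(\delta)$, with $d\deg\cL\geq\deg\cM|_C+2$ for all families. Choose also a line bundle $\cG$ on $\Gamma$ of degree $b+2\gamma+1$, and a point $o\in\Gamma$ over which none of our covers is branched. Write $|\cG|=\PP^p$, so that $p=O(d\delta)$.

\smallskip
{\it Step 1: a parameter space.} Let $P^\circ\subset\PP^p$ be the set of reduced divisors which avoid $o$. Let $\beta:\cH\to P^\circ$ be the Hurwitz space whose fiber over $\Delta$ consists of the connected degree $d$ covers $\pi:C'\to\Gamma$ which are simply branched over $b$ points of $\Delta$ and unbranched elsewhere, together with a numbering of $\pi^{-1}(o)$. It carries a universal cover, and $\beta$ is finite \'etale. Counting monodromy representations gives
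$$\deg\beta\leq(d!)^{2\gamma}d^{2\deg\cG}\leq d^{O(d\delta)}.$$

Let $\cE$ be the vector bundle on $\cH$ with fibers $H^0(C',\omega_{C'}\otimes\pi^*\cL)^{N'+1}$. Its rank $\varrho$ is $O(d\delta)$. An element $\eta$ of a fiber is a tuple of rational sections of $\pi^*(\omega_\Gamma\otimes\cL)$, with poles bounded by the ramification divisor. If $\kappa\in H^0(\cG)$ is an equation of $\Delta$, it follows that
\begin{equation}\label{pair}
\big(\kappa,\ \kappa\Nm(u\cdot\eta)\big)\in H^0(\cG)\times\Big(H^0\big(\cG\otimes(\omega_\Gamma\otimes\cL)^d\big)\otimes\CC[u]_d\Big).
\end{equation}
Let $W$ be the closure of the set of all such pairs. It is invariant under scaling either factor. For fixed $C'$, the homogeneous map $\eta\mapsto\Nm(u\cdot\eta)$ vanishes only at $0$, so it is finite. Hence $W$ has pure dimension $p+1+\varrho$.

\smallskip
{\it Step 2: the degree of $W$.} Evaluating a polynomial of bidegree $(i,j)$ on \eqref{pair} gives a section $Q$ of
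$$\beta^*\OO(i+j)\otimes\Sym^{dj}\cE^\vee.$$
Fix $\Delta_0\in P^\circ$. We claim that $Q=0$ if $Q$ vanishes to order greater than $i+j$ at all points of $\beta^{-1}(\Delta_0)$.

It suffices to check this over each line $\ell\subset\PP^p$ through $\Delta_0$. By semistable reduction, each component of $\beta^{-1}(\ell)$ has a finite cover, with smooth completion $T$, over which the universal curve extends to a smooth projective surface $a:\cC\to T$ with reduced fibers and a morphism $\pi:\cC\to\Gamma$.

The bundle $a_*(\omega_{\cC/T}\otimes\pi^*\cL)$ is nef. Indeed, let $\cC'$ be the double cover of $\cC$ branched along the pullback of a general member of $|\cL^2|$. Our bundle is a direct summand of the direct image of $\omega_{\cC'/T}$, which is nef by Fujita's theorem \cite{Fu}. The sum of $N'+1$ copies is thus a nef extension $\overline\cE$ of the pullback of $\cE$.

Because the fibers of $a$ are reduced, $\cC\to\Gamma\times T$ is finite \'etale over the generic point of every $\Gamma\times\{t\}$. Let $\kappa$ and $\eta$ be local sections on $T$ of the pullback of $\OO_\ell(-1)$ and of $\overline\cE$. Then $\kappa\Nm(u\cdot\eta)$ has neither vertical nor horizontal poles, so it is regular. Hence $Q$ extends to a section of $\OO_\ell(i+j)\otimes\Sym^{dj}\overline\cE^\vee$ on $T$. By nefness, a nonzero section of this bundle has at most $(i+j)\deg(T/\ell)$ zeros. Ours has more over $\Delta_0$, which proves the claim.

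By the claim, the polynomials of degree at most $t$ span on $W$ a space of dimension at most
\begin{multline*}
\deg\beta\sum_{i+j\leq t}\binom{i+j+p}{p}\binom{dj+\varrho-1}{\varrho-1}\\
\leq\deg\beta\,\binom{t+p+1}{p+1}\binom{dt+\varrho}{\varrho}.
\end{multline*}
Comparing the coefficients of $t^{p+1+\varrho}$ yields
$$\deg W\leq\deg\beta\cdot d^\varrho\binom{p+1+\varrho}{\varrho}\leq d^{O(d\delta)}.$$

\smallskip
{\it Step 3: our covers.} The bundle $\omega_C\otimes\pi^*\cL\otimes\cM^{-1}$ has degree at least $2g$, so it has a nonzero section $\sigma$. Put $\eta=\sigma y$. Let $\kappa$ be a general section of $\cG$ vanishing on the branch divisor of $C\to\Gamma$, counted with multiplicities. Its remaining $2\gamma+1$ zeros are simple and avoid $o$ and the branch points.

The resulting pair \eqref{pair} lies in $W$. To see this, deform $C\to\Gamma$ to simply branched covers by perturbing the local maps $z\mapsto z^e$. The sections $\eta$ and $\kappa$ extend to the deformation, with $\kappa$ still vanishing on the branch divisor, because the relevant groups $H^1$ vanish.

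Finally, $\Phi|_\Gamma$ is proportional over $\CC(\Gamma)$ to the nonzero form $\Psi=\kappa\Nm(u\cdot\eta)$. Proportionality is expressed by $2\times2$ minors, which are bilinear equations. For given $\Psi$, their solution space is $H^0(\Gamma,\cJ)\cdot\Phi'|_\Gamma$, of dimension $O(\delta)$. Apply Lemma \ref{linear} with $w=1$.
\end{proof}

\subsection{From $\Gamma$ to $Z$}
We use equations which say that the hypersurface $\Phi=0$ has vanishing second fundamental form. For a function $P(u)$ and vectors $a,b\in\CC^{N'+1}$, let subscripts denote directional derivatives, and put
$$G(P)=P_{aa}P_b^2-2P_{ab}P_aP_b+P_{bb}P_a^2.$$
The product rule gives
\begin{equation}\label{product}
G(QP)\equiv Q^3G(P)\pmod P.
\end{equation}
Over the algebraic closure of $\CC(Z)$, the form $\Phi'$ is a product of pairwise nonproportional linear forms. By \eqref{product} it divides $G(\Phi')$, and the quotient has regular coefficients by Gauss's lemma. Hence
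\begin{equation}\label{flat}
G(\Phi)=\Phi\,\Theta,
\end{equation}
where $\Theta$ is a polynomial of multidegree $(2d-4,2,2)$ in $(u,a,b)$ with coefficients in $H^0(Z,\cN^2)$.

\begin{lemma}\label{kernel}
For $j\geq1$, consider the pairs of forms $(\dot\Phi,\dot\Theta)$, with coefficients in $H^0(\Gamma,\cN(-jA))$ and $H^0(\Gamma,\cN^2(-jA))$, which solve the linearization of \eqref{flat} at $(\Phi|_\Gamma,\Theta|_\Gamma)$. They form a space of dimension $O(d\delta)$. This space is zero for $j>j_0$, where $j_0=O(1)$.
\end{lemma}

\begin{proof}
The form $\dot\Phi$ determines $\dot\Theta$, so we count the $\dot\Phi$. On $C$, write $\pi^*\Phi=(u\cdot y)\,\Pi$. Let $\cK\subset\OO_C^{N'+1}$ be the subbundle $u\cdot y=0$, and set
$$h=(\dot\Phi/\Pi)|_\cK.$$
This is a rational function of $u\in\cK$, homogeneous of degree one.

We first show that $h$ is linear. Work over $\CC(C)$, in coordinates $u_0,\dots,u_{N'}$ with $u_0=u\cdot y$, and let $\varepsilon^2=0$. In the local ring at $(u_0)$, the form $\Phi+\varepsilon\dot\Phi$ is a unit times $u_0+\varepsilon h$. By the linearized equation and \eqref{product}, $u_0+\varepsilon h$ divides $G(u_0+\varepsilon h)$. If $b$ is the $u_0$-direction and $a$ lies in the hyperplane $u_0=0$, then $G(u_0+\varepsilon h)=\varepsilon h_{aa}$. So $h_{aa}=0$ for all such $a$, and $h$ is linear. By the Euler sequence, $h$ is a rational section of
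$$\cK^\vee\otimes\cM(-j\pi^*A)=y^*T_{\PP^{N'}}(-j\pi^*A).$$

Next we bound its poles. Let $c\in C$ have ramification index $e$, and choose local coordinates with $\pi(z)=z^e$. Near $c$,
$$\Pi=\pi^*\phi\cdot\Pi'\cdot\prod_{\zeta^e=1,\ \zeta\neq1}u\cdot y(\zeta z),$$
where $\Pi'$ comes from the other points of the fiber of $\pi$. Since $y$ is injective on $C$, the form $\Pi'$ is not identically zero on $\cK_c$. On $\cK$, the factor indexed by $\zeta$ equals $u\cdot(y(\zeta z)-y(z))$. It vanishes to order exactly one in $z$, because $y$ is an immersion. By Gauss's lemma, the poles of $h$ are thus bounded by $R+\pi^*\dv\phi$, where $R$ is the ramification divisor.

The bundle $y^*T_{\PP^{N'}}$ is globally generated of degree $O(d\delta)$, so its invertible subsheaves have degree at most $O(d\delta)$. Also $\deg(R+\pi^*\dv\phi)=O(d\delta)$ and $\deg\pi^*A|_C\geq d\delta$. Therefore $h$ is a regular section of a bundle of rank $N'$ whose invertible subsheaves have degree at most $O(d\delta)-jd\delta$. Taking jets at one point shows that the space of such sections has dimension $O(d\delta)$. It is zero once $j$ exceeds a constant.

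If $h=0$, then $\dot\Phi$ is divisible by $u\cdot y$ and all its conjugates. It then lies in $H^0(\Gamma,\cJ(-jA))\cdot\Phi'|_\Gamma$. This space has dimension $O(\delta)$, and it too is zero once $j$ exceeds a constant.
\end{proof}

\begin{proposition}\label{envelope}
The tuples $\bc$ make up a small set.
\end{proposition}

\begin{proof}
The form $\Theta|_\Gamma$ is the unique solution of a linear system determined by $\Phi|_\Gamma$, namely \eqref{flat} restricted to $\Gamma$. By Proposition \ref{restriction} and Lemma \ref{linear}, the set of pairs $p=(\Phi|_\Gamma,\Theta|_\Gamma)$ is small.

For $i=1,2,3$, filter $H^0(Z,\cN^i)$ by the order of vanishing along $\Gamma$, and choose a splitting of the filtration. By Lemma \ref{sections}, these spaces have dimension at most $d^{O(1)}\delta$, and the orders which occur are $O(d)$. The conormal bundle of $\Gamma$ is $\OO_\Gamma(-A)^{\oplus(k-1)}$. So the $j$-th graded piece embeds in the sum of $\binom{j+k-2}{k-2}$ copies of $H^0(\Gamma,\cN^i(-jA))$.

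Write $(\Phi,\Theta)=(p,z_1,z_2,\dots)$ according to the splittings. Orders of vanishing add under multiplication. For $j\geq1$, the $j$-th component of \eqref{flat} therefore has the form
$$\Lambda_j(p)z_j=Q_j(p,z_1,\dots,z_{j-1}),$$
with total degree at most three and weighted degree at most $j$. Here $\Lambda_j(p)$ is the linearization in Lemma \ref{kernel}, applied to each of the copies above. That lemma allows us to take $c_j=O(d\delta)$ for $j\leq j_0$ and $c_j=0$ otherwise. By Lemma \ref{linear}, the set of forms $\Phi$ is small.

Now substitute $u_{i0}=u^0_i$, and $u_{ij}=0$ for $j>0$. This turns $\Phi$ into the nonzero form $\phi\Nm(w_0)\Nm(u^0\cdot x)$. Each entry of $\bc$ is proportional to this form over $\CC(Z)$, which again is a bilinear condition. As $\Ch$ is primitive on $Z$, the solution space for each entry is $H^0(Y,\cJ')\cdot\Ch$. It has dimension $O(\delta)$ by Lemma \ref{sections}. A last application of Lemma \ref{linear} finishes the proof.
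\end{proof}

\subsection{Smoothness over $U$}
For $c=(c_0,\dots,c_r)\in\mathsf P^{r+1}$, let $F(c)\subset\PP^N$ be the subscheme with equations
$$c_l(S_0x,\dots,S_nx)=0,$$
where $0\leq l\leq r$ and the $S_i$ run through all skew-symmetric matrices. Taking coefficients with respect to the $S_i$ gives finitely many equations, linear in $c$ and of degree $(n+1)d$ in $x$. The following fact is classical; compare \cite{Cat}.

\begin{lemma}\label{chow}
Let $F\subset\PP^N$ be a connected $n$-dimensional submanifold of degree $d$. If the $c_l$ are multiples of its Chow form $\Ch_F$, not all zero, then $F(c)=F$ as schemes.
\end{lemma}

\begin{proof}
The $S_ix$ are arbitrary linear forms vanishing at $x$, so the underlying sets agree. Use affine coordinates $\xi$ centered at a point of $F$. General linear forms $u^1,\dots,u^n$ in $\xi$ cut $F$ transversally in $d$ points, and they define a local retraction $\xi\mapsto p(\xi)$ onto $F$ along their level sets. Let $u^0$ be a linear form in $\xi$ which does not vanish at the other $d-1$ points. The function
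$$\Ch_F\big(u^0-u^0(\xi),\dots,u^n-u^n(\xi)\big)$$
is one of our equations. Near the origin it is a unit times $u^0(p(\xi)-\xi)$. As $u^0$ varies, these functions generate the ideal of $F$.
\end{proof}

Consider the cones
\begin{align*}
\mathsf Z_1&=\{c\mid\dim F(c)\geq n\},\\
\mathsf Z_2&=\{c\mid\dim T_xF(c)>n\text{ for some }x\in F(c)\}.
\end{align*}
Both are defined by homogeneous equations of degree $d^{O(1)}$. Indeed, by Macaulay's theorem, forms of degree at most $e$ have a common zero in $\PP^N$ if and only if they fail to generate all forms of degree $(N+1)e$. This is the vanishing of minors of size $\binom{(N+1)e+N}{N}$. For $\mathsf Z_1$, apply it to the equations of $F(c)$ together with $n$ arbitrary linear forms. For $\mathsf Z_2$, apply it to the equations of $F(c)$ together with the minors of size $N-n$ of their Jacobian matrix.

Multiplying by all monomials of suitable degrees, we may assume that the equations $\Xi_\alpha$ of $\mathsf Z_2$ have a common degree $\epsilon\leq d^{O(1)}$.

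Call an element $\bc\in H^0(Y,\cA)\otimes\mathsf P^{r+1}$ {\it good} if $\bc(b)\in\mathsf Z_1\setminus\mathsf Z_2$ for every $b\in U$. The tuples attached to our families are good by Lemma \ref{chow}.

\begin{proposition}\label{cover}
The tuples attached to our families can be covered by irreducible varieties, each of which has a dense open subset of good points. The number of varieties is at most $d^{O(d\delta)}$ if $r=1$ or $D=\emptyset$, and at most $(d\delta)^{O(d\delta)}$ in general.
\end{proposition}

\begin{proof}
Take the algebraic set given by Proposition \ref{envelope}, and impose the condition that $\bc(b)\in\mathsf Z_1$ for all $b\in Y$. By \eqref{bezout}, the resulting set $J$ has dimension $O(d\delta)$ and degree $d^{O(d\delta)}$. A point $\bc\in J$ is good if and only if the sections $\Xi_\alpha(\bc)$ of $\cA^\epsilon$ have no common zero on $U$. If $D=\emptyset$, this condition is open, and we take the components of $J$ which contain one of our tuples.

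Let $r=1$. For good $\bc$, the greatest common divisor $E$ of the $\Xi_\alpha(\bc)$ is supported on $D$ and has degree at most $d^{O(1)}\delta$. Since $\#D\leq\delta+2$, there are $d^{O(\delta)}$ possibilities for $E$, by \eqref{binom}. For each of them, let $J_E\subset J$ be the locus where all $\Xi_\alpha(\bc)$ vanish on $E$. Its degree is $d^{O(d\delta)}$ by \eqref{bezout}. On $J_E$, it is an open condition that the induced sections of $\cA^\epsilon(-E)$ have no common zero on $Y$, and this condition implies goodness. We take the components of the $J_E$ which meet these open sets.

For the general case, note that $(\deg E)H-E$ is nef for every effective divisor $E$ on $Y$. Indeed, given $b\in Y$, a general linear projection $\lambda:Y\to\PP^r$ is \'etale at $b$ and sends no point of $E\setminus\{b\}$ to $\lambda(b)$. Then $\lambda^*\lambda_*E-E$ is effective and avoids $b$.

Let $J_1\subset J$ be closed and irreducible, with projective closure $\overline{J_1}$. Measure degrees in $\overline{J_1}\times Y$ by $\OO(1)\boxtimes\OO(H)$. The product itself has degree at most $(d\delta)^{O(1)}\deg J_1$. Both $\cA$ and $D$ are effective of degree $O(d\delta)$. By the preceding paragraph, a proper intersection with some $\Xi_\alpha=0$, with $D$, or with a member of $|H|$ multiplies the degree of a subvariety by at most $(d\delta)^{O(1)}$.

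Let $\cB\subset J_1\times U$ be the common zero set of the $\Xi_\alpha$. If $\cB$ does not dominate $J_1$, we keep $J_1$ as one of our varieties. Otherwise let $\cB_1$ be a dominating component. Starting from $\overline{J_1}\times Y$, we reach its closure by cutting successively with suitable $\Xi_\alpha$ and choosing components. Cutting further with general members of $|H|$ gives an irreducible $V\subset\overline{\cB_1}$ which is generically finite and surjective over $\overline{J_1}$ and is not contained in $\overline{J_1}\times D$. We have made $r$ cuts in total.

Every good point of $J_1$ lies in the image of $V\cap(\overline{J_1}\times D)$. This image has smaller dimension than $J_1$, and its degree is at most $(d\delta)^{O(1)}\deg J_1$. We replace $J_1$ by the components of the affine part of this image and repeat. Starting from the components of $J$, the process ends after $O(d\delta)$ rounds, which gives the stated bound.
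\end{proof}

The following proposition completes the proof of Theorem \ref{general}.

\begin{proposition}
The families whose tuples lie in one of the varieties of Proposition \ref{cover} occur in a single deformation over a smooth connected curve.
\end{proposition}

\begin{proof}
If the variety is a point, the families are isomorphic by Lemma \ref{chow}. Otherwise choose an irreducible curve in it which passes through the finitely many tuples and meets the dense open set of good points. Remove the finitely many points which are not good, and let $T$ be the normalization.

The schemes $F(\bc_t(b))$ are the fibers of a closed subscheme $\XX'\subset U\times T\times\PP^N$. Each has dimension $n$, and all its tangent spaces have dimension at most $n$. Let $\XX$ be an irreducible component of $\XX'$ of dimension $n+r+1$ which dominates $U\times T$. At every point of $\XX$, the tangent space of $\XX'$ has dimension at most $n+r+1$. Hence $\XX'$ is smooth and equal to $\XX$ near that point, and its map to $U\times T$ is a submersion there.

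So $\XX\to U\times T$ is smooth, projective and surjective, and its fibers are unions of connected components of the $F(\bc_t(b))$. By Lemma \ref{chow}, the given families occur in it. By Ehresmann's theorem, all fibers $F$ are connected and satisfy $m\,c_1(K_F)=c_1(\OO_F(1))$. Their canonical bundles are therefore ample.

Finally, the coarse moduli space of canonically polarized manifolds is separated \cite{V}. The parameters $t$ for which all fibers over $U\times\{t\}$ are isomorphic thus form a closed subset of $T$. It contains none of the given families, and we remove it.
\end{proof}

\section{The lower bound}

We prove Theorem \ref{lower}, beginning with families of curves. The starting point is a Kodaira fibration of Bryan and Donagi \cite[Section 2.1]{BD}. We vary it by \'etale covers, as one does in counting hyperbolic manifolds \cite{BGLM}, and by twists.

Let $B_0$ be the genus two curve $y^2=x^6-1$. The automorphism $\sigma(x,y)=(e^{2\pi i/3}x,-y)$ has no fixed point. Let $\varphi:C\to B_0$ be the \'etale cover with group $H_1(B_0,\ZZ/2)$. It has degree $16$, and $C$ has genus $17$. The graphs of $\varphi$ and $\sigma\varphi$ are disjoint curves in $B_0\times C$. The class of their sum is divisible by two, as one sees from its K\"unneth components and the vanishing of $\varphi^*$ on $H^1(B_0,\ZZ/2)$. Let $X_0\to B_0\times C$ be a double cover branched along them.

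Let $B\to B_0$ be a connected \'etale cover of degree $q-1$, and put $U=B\setminus S$. For a connected \'etale cover $C'\to C$ of degree $k$, let $X(C')\to U\times C'$ be the pullback of $X_0$. Its branch curve is \'etale over both factors. Thus $X(C')\to U$ is a smooth family of curves $F$, and if $R$ denotes the ramification divisor, then
$$\deg K_F=96k,\qquad\deg R|_F=32k.$$

\begin{lemma}\label{many}
There are at least $\max\{(k!)^{15}/32,\ k^\chi/4032\}$ isomorphism classes of admissible families of curves of genus $48k+1$ over $U$.
\end{lemma}

\begin{proof}
Let $t$ be a local coordinate on $U$. The vector field $\partial/\partial t$ on $U\times C'$ lifts to a meromorphic vector field on $X(C')$ with a pole of order exactly one along $R$. If the family were isotrivial, $\partial/\partial t$ would also have a holomorphic lift. The difference would give a nonzero section of $T_F(R)$, which has negative degree. So the family is admissible.

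Suppose that $X(C')\cong X(C'')$ over $U$, with ramification divisors $R$ and $R'$. On each fiber, the two meromorphic lifts differ by a section of $T_F(R+R')$, which has degree $-32k$. Hence they agree. Their integral curves are the fibers of the maps to $C'$ and $C''$, and these fibers are connected. We obtain an isomorphism $C'\cong C''$ which identifies the branch curves in $U\times C'$ and $U\times C''$.

The branch curve determines the composite $C'\to B_0$ up to two choices, and hence the map $C'\to C$ up to $32$ choices. Since $\pi_1(C)$ maps onto a free group of rank $17$, it has at least $(k!)^{16}$ transitive actions on $k$ letters. So $C$ has at least $(k!)^{15}$ nonisomorphic connected covers of degree $k$. This gives the first bound.

For the second, take $C'\to C$ cyclic. Then $\ZZ/k$ acts faithfully on $X(C')$ over $U$, and we may twist the family by any homomorphism $\alpha:\pi_1(U)\to\ZZ/k$. There are at least $k^{\chi+1}$ of these. All twists have the same pullback to the universal cover of $U$. An isomorphism between the twists by $\alpha$ and $\alpha'$ lifts to a fiberwise automorphism of this pullback, which together with $\alpha$ determines $\alpha'$. Such an automorphism is determined by its action on one fiber. By Hurwitz's bound there are at most $84\cdot48k=4032k$ of them, and the second bound follows.
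\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Multiply the families of Lemma \ref{many} by the constant factor $B_0^{n-1}$. We obtain admissible families of $n$-folds of volume $96\cdot2^{n-1}n!\,k$.

The outer action of $\pi_1(U)$ on $\pi_1(F)\times\pi_1(B_0)^{n-1}$ depends, up to conjugacy, only on the deformation type. The factors of this group are centerless and directly indecomposable, so every automorphism permutes them. As $F$ has genus greater than two, $\pi_1(F)$ is preserved. The deformation type therefore determines the monodromy in $\operatorname{Out}(\pi_1(F))$ up to conjugacy. Allowing for orientation, this leaves at most two conjugacy classes of monodromies in the mapping class group.

By the rigidity theorem of Imayoshi and Shiga \cite{IS}, a nonisotrivial family of curves over $U$ is determined by its monodromy. Each deformation type thus contains at most two of our families. With $k=\lfloor v/(96\cdot2^{n-1}n!)\rfloor$, we conclude that
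$$\Num(U;n,v)\geq\frac12\max\left\{\frac{(k!)^{15}}{32},\ \frac{k^\chi}{4032}\right\}.$$
For a suitable $c=c(n)>0$ and all $v\geq v_0(n)$, the right hand side is at least $v^{c(v+\chi)}$.
\end{proof}

\end{document}
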